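\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand\CC{\mathbb{C}}
\newcommand\LL{\mathbb{L}}
\newcommand\NN{\mathbb{N}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\OO{\mathcal{O}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\del{\partial}
\newcommand\eps{\varepsilon}
\newcommand\ol[1]{\overline{#1}}
\newcommand\wt[1]{\widetilde{#1}}
\newcommand\ev{\mathrm{ev}}
\newcommand\IC{\mathrm{IC}}
\DeclareMathOperator\gr{gr}
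\DeclareMathOperator\ch{ch}
\DeclareMathOperator\spec{sp}

\begin{document}

\title[Positivity in motivic quantum $K$-theory]{Positivity in equivariant motivic quantum $K$-theory of homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The motivic Chern classes of spaces of rational curves in a flag variety $G/P$ define a one-parameter deformation of its torus-equivariant quantum $K$-theory. We show that this deformation is associative and that, after multiplication by an explicit polynomial built from the coroots, its structure constants in the basis of motivic Segre classes alternate in sign. The polynomial can be omitted for $G/B$, but not in general. Sign alternation in equivariant quantum $K$-theory is the leading term of this statement, and sign alternation for equivariant motivic Segre classes is its part of curve degree zero. Each structure constant is computed by the Hodge filtration on the twisted intersection cohomology of a family of affine varieties of quasimaps. A vanishing theorem places that cohomology in one degree, and nearby and vanishing cycles split its character into positive terms.
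\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Products of Schubert classes on a flag variety $X=G/P$ have predictable signs in each of the standard cohomology theories. Graham proved this in equivariant cohomology \cite{Gra}, and Brion in $K$-theory \cite{Bri}. Anderson, Griffeth and Miller united the two results \cite{AGM}. They treated both natural bases of $K_T(X)$, the structure sheaves of Schubert varieties and the ideal sheaves of their boundaries, and they proposed combining their theorem with Mihalcea's positivity in equivariant quantum cohomology \cite{Mih}.

The subject has since grown in two directions. The first is the one they proposed. Sign alternation in the equivariant quantum $K$-theory of Givental and Lee \cite{Giv00,Lee} has just been proved by Buch, Chaput, Mihalcea and Perrin for all $G/P$ \cite{BCMP}, and by Yang for $G/B$ \cite{Yan}.

The second direction replaces Schubert classes by the motivic Segre classes $S^w$ of Schubert cells. These depend on a parameter $t$. They reduce to the two bases of \cite{AGM} at $t=0$ and, up to duality, at $t=\infty$, and they are normalized forms of the $K$-theoretic stable envelopes of $T^*X$ \cite{AMSS,FRW}. Knutson and Zinn-Justin found positive rules for multiplying them on flag varieties of type $A$ with at most two steps, or three steps nonequivariantly \cite{KZ}. Sch\"urmann, Simpson and Wang proved sign alternation for all $G/P$ in the nonequivariant limit $t=1$ \cite{SSW}.

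We prove a theorem that contains the sign alternation found in both directions. Section~\ref{s:product} constructs a quantum product $\star$ whose three-point invariants are the motivic Chern classes of the varieties of maps $\PP^1\to X$. It uses logarithmic forms of every degree on the space of stable maps, and the forms of top degree alone give quantum $K$-theory. Theorem~\ref{t:main} says that, for an explicit polynomial $h(q,t)$, the coefficient of $q^dS^w$ in $h\cdot S^u\star S^v$ is $(-1)^{\int_dc_1(X)+\ell(w)-\ell(u)-\ell(v)}$ times a sum of terms
$$
 t^p\,e^{-\gamma}\prod_{\beta\in I}\frac{e^{-\beta}-1}{1-te^{-\beta}}
 \prod_{\beta\in J}\frac{1-t}{1-te^{-\beta}},
$$
where $I$ and $J$ are disjoint sets of positive roots and $\gamma$ is a sum of positive roots. Letting $t\to\infty$ recovers the theorem of \cite{BCMP,Yan}, in a sharper form (Corollary~\ref{c:QK}). Setting $q=0$ gives positivity for equivariant motivic Segre classes on every $G/P$ (Corollary~\ref{c:segre}).

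The proofs in \cite{AGM,BCMP,Yan} apply Kawamata--Viehweg vanishing on mixing spaces, and so control the two extreme powers of $t$. For the intermediate powers we use the topological fact behind such vanishing theorems \cite{EV}: a local system on an affine variety with nontrivial monodromy at infinity has cohomology only in the middle degree. Section~\ref{s:incidence} builds the local system from the values of a quasimap at the three marked points. (The value at the third point supplies the nef and big divisor in \cite{BCMP,Yan}.) In place of mixing spaces we let one Schubert variety move over the unipotent group, and recover the equivariant coefficient from the character of the resulting Hodge module (Sections~\ref{s:characters} and~\ref{s:coefficients}).

One more obstacle remains. The varieties of maps are not affine in general, and the signs of the product $\star$ itself are in fact wrong for $\PP^2$ (Example~\ref{ex:P}). Allowing base points makes these varieties affine but singular, so cohomology must be replaced by intersection cohomology. Section~\ref{s:quasimaps} shows that this replacement multiplies the whole product by the single polynomial $h$. The vanishing theorem follows in Section~\ref{s:vanishing}.

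Our coefficients are dimensions of vector spaces; we do not give a combinatorial rule for them. We also leave open the comparison of $\star$ with the quasimap quantum $K$-theory of $T^*X$, which is defined in type $A$ \cite{Oko}.

\section{Flag varieties, rational curves, and Hodge modules}\label{s:background}

All varieties and stacks are over $\CC$. Euler characteristics of coherent sheaves are $T$-equivariant.

\subsection{Lie theory}\label{sub:lie}
Let $G$ be a semisimple group of adjoint type, with maximal torus, Borel subgroup and parabolic subgroup $T\subseteq B\subseteq P$. Let $B^-$ be the opposite Borel subgroup, $U$ the unipotent radical of $B$, and $R^+\subseteq R$ the positive roots, with simple roots $\alpha_i$. The root lattice is $\Lambda$, so $R(T)=\ZZ[\Lambda]$. Set $X=G/P$.

A \emph{degree} is a tuple $d=(d_i)$ of nonnegative integers indexed by the simple roots outside the Levi subgroup of $P$, that is, an effective curve class on $X$. Put $|d|=\sum d_i$ and $c(d)=\int_dc_1(X)$. The degree of a positive coroot is the tuple of its coefficients on the corresponding simple coroots. For a degree $\delta\neq0$, let $n(\delta,k)$ be the number of positive coroots of degree $\delta$ and height $k$. If $w_P$ is the longest element for the Levi subgroup, then $c_1(X)$ corresponds to $\rho+w_P\rho$. Applying $w_P$ therefore gives
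\begin{equation}\label{eq:sym}
 n(\delta,k)=n(\delta,c(\delta)-k).
\end{equation}

\subsection{Schubert varieties and motivic Segre classes}\label{sub:segre}
For a minimal coset representative $w\in W^P$, let $X_w$ and $X^w$ be the closures of $BwP/P$ and $B^-wP/P$. Fix Bott--Samelson resolutions $\phi\colon\wt X_w\to X_w$ and $\phi\colon\wt X^w\to X^w$. In each, the complement $\del$ of the open cell is a normal crossings divisor whose strata are stable under $B$ or $B^-$, respectively \cite[Section~9]{AGM}.

For a vector bundle $E$, write $\lambda(E)=\sum_p(-t)^p[\bigwedge^pE]$, and set $\lambda_X=\lambda(\Omega_X)$. We extend scalars in equivariant $K$-theory to $R(T)[t][(1-te^\beta)^{-1}:\beta\in R]$, which makes $\lambda_X$ invertible. Define
$$
 S^w=\lambda_X^{-1}\,\phi_*\big(\lambda(\Omega_{\wt X^w}(\log\del))\cdot\OO(-\del)\big),
 \qquad
 S_w=\lambda_X^{-1}\,\phi_*\lambda(\Omega_{\wt X_w}(\log\del)).
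$$
Thus $\lambda_XS^w$ is the motivic Chern class of the open cell in $X^w$, with the usual parameter $y$ equal to $-t$. The $S^w$ and the $S_w$ are dual bases \cite[Theorem~7.1]{MNS}:
\begin{equation}\label{eq:dual}
 \chi(X,\lambda_X\,S^u\,S_w)=\delta_{u,w}.
\end{equation}

\subsection{Stable maps and quasimaps}\label{sub:maps}
The stack $\ol M_d=\ol M_{0,3}(X,d)$ is smooth and proper of dimension $\dim X+c(d)$, with projective coarse space. Its boundary $D$ has normal crossings, with one local branch for each node of the curve \cite{FP}. The complement $M_d$ is the variety of maps $\PP^1\to X$ of degree $d$, marked at $0,1,\infty$. Write
$$
 D=D_0+D_1+D_2+D_3,
$$
where a node belongs to $D_0$ if it cuts off no marked point, and to $D_i$ if it cuts off the $i$th marked point alone.

Embed $X$ in $\prod\PP(V_i)$, using the fundamental representations $V_i$ of the simply connected cover of $G$ at the simple roots outside the Levi subgroup. A \emph{quasimap} of degree $d$ is a tuple $(\psi_i)$, where $\psi_i$ is a nonzero $V_i$-valued polynomial of degree at most $d_i$, taken up to scalar, whose general value lies in $X$. By $\psi_i(\infty)$ we mean the coefficient of $z^{d_i}$. Quasimaps form a projective variety $\ol Q_d$ containing $M_d$ as a dense open set. Each one consists of a divisor of base points $\sum\delta_kx_k$ and a map of degree $d-\sum\delta_k$. There is a morphism $\pi\colon\ol M_d\to\ol Q_d$ that replaces each tree attached to the central component by a base point of the same degree \cite[Section~11]{Giv96}.

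Let $Q_d\subseteq\ol Q_d$ be the open set with no base point at $0$, $1$ or $\infty$. It has an evaluation map to $X^3$, and $\pi^{-1}(Q_d)$ is the complement of $D_1+D_2+D_3$. Let $\IC_d$ be the intersection complex of $Q_d$, shifted so that its restriction to $M_d$ is $\QQ$.

\subsection{Hodge modules}\label{sub:hodge}
We use Saito's mixed Hodge modules \cite{Sai88,Sai90}, with right $\cD$-modules; the constant module on a smooth $n$-fold is $\omega$, with $\gr^F_{-n}\omega=\omega$. The symbol $\cH^i$ denotes cohomology in the sense of Hodge modules, which is perverse cohomology on the underlying sheaves. Morphisms of mixed Hodge modules are strict for $F$. A \emph{Hodge summand} is a filtered direct summand of the filtered $\cD$-module underlying a mixed Hodge module.

Let $\cN$ be a Hodge summand on an affine space and $x$ one of the coordinates. The Kashiwara--Malgrange filtration $V$ along $x=0$ is increasing, exhaustive and discretely indexed by $\QQ$, and $x\del_x-a$ is nilpotent on $\gr^V_a\cN$. By \cite[3.2.1]{Sai88}, there are isomorphisms
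\begin{equation}\label{eq:V}
\begin{aligned}
 x&\colon F_kV_a\cN\to F_kV_{a-1}\cN &&\text{for }a<0,\\
 \del_x&\colon F_k\gr^V_a\cN\to F_{k+1}\gr^V_{a+1}\cN &&\text{for }a>-1.
\end{aligned}
\end{equation}
Up to a shift of $F$, the modules $\bigoplus_{-1\le a<0}\gr^V_a$ and $\gr_0^V$ underlie the nearby and unipotent vanishing cycle functors, which are exact. In particular, $\gr^V_a\cN$ is a Hodge summand on $\{x=0\}$ for $-1\le a\le0$.

A rank one local system $L$ of finite order is a summand of the direct image of $\CC$ from a cyclic cover, so its direct images give Hodge summands. They are computed as follows.

\begin{thm}[Saito]\label{t:saito}
Let $f\colon\ol Z\to U$ be a morphism from a smooth separated Deligne--Mumford stack whose coarse space is projective over $U$. Let $\Delta$ be a normal crossings divisor whose complement $Z$ is a variety. Let $\cL$ be a line bundle with a logarithmic connection that has residues in $(0,1]$ and defines a local system $L$ of finite order on $Z$. Filter the de Rham complex
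$$
 \cC=\Omega^\bullet_{\ol Z}(\log\Delta)\otimes\cL\otimes f^*\cD_U
 \quad\text{by}\quad
 F_k\cC^p=\Omega^p_{\ol Z}(\log\Delta)\otimes\cL\otimes f^*F_{k+p}\cD_U.
$$
Then $Rf_*\cC$ is strict, and $R^if_*\cC$ is the Hodge summand $\cH^i(f|_Z)_!L$.
\end{thm}
\begin{proof}
For varieties, with any smooth target, this is \cite[2.14 and 3.11]{Sai90}. For a stack, embed the coarse space in $A=\PP^N\times U$. \'Etale locally on $A$ we have $\ol Z=[W/\Gamma]$, with $\Gamma$ finite and $W$ smooth and finite over $A$. The filtered direct image from $\ol Z$ to $A$ is the $\Gamma$-invariant part of the one from $W$. It is therefore strict, and its only cohomology is the Hodge summand given by the extension of $L$ by zero. These local identifications are canonical, so they glue. Now apply \cite[2.14]{Sai90} to $A\to U$.
\end{proof}

\section{The motivic quantum product}\label{s:product}

For $a_1,a_2,a_3\in K_T(X)$, set
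$$
 \langle a_1,a_2,a_3\rangle=\sum_dq^d\,\chi\Big(\ol M_d,\ \lambda(\Omega(\log D))\cdot\OO(-D)\cdot\prod_i\ev_i^*a_i\Big).
$$
This pairs $a_1\boxtimes a_2\boxtimes a_3$ with the motivic Chern classes of the maps $M_d\to X^3$. The form $\langle\,\cdot\,,\cdot\,,1\rangle$ is nondegenerate, since it is so modulo $q$ by \eqref{eq:dual}.

\begin{defn}\label{d:product}
The \emph{motivic quantum product} on $K_T(X)[[q]]$ is
$$
 a_1\star a_2=\lambda_X^{-1}\sum_dq^d\,\ev_{3*}\big(\lambda(\Omega(\log D))\cdot\OO(-D_0-D_1-D_2)\cdot\ev_1^*a_1\cdot\ev_2^*a_2\big).
$$
\end{defn}

Modulo $q$ this is the usual product. The next proof adapts Givental's argument for quantum $K$-theory \cite{Giv00}.

\begin{prop}\label{p:ring}
The product $\star$ is commutative and associative, with identity $1$. It is characterized by $\langle a_1\star a_2,a_3,1\rangle=\langle a_1,a_2,a_3\rangle$.
\end{prop}
\begin{proof}
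Commutativity is clear. Consider the morphism $\ol M_{0,4}(X,d)\to\ol M_{0,4}=\PP^1$. It is flat and log smooth: over the boundary point $12|34$ it is locally the product of the smoothing parameters of the nodes separating $\{1,2\}$ from $\{3,4\}$. Let $\Omega_{\mathrm{rel}}$ be its relative logarithmic cotangent bundle. Let $E_4$ be the divisor of nodes cutting off the fourth marked point alone, and $E$ the rest of the horizontal boundary. If $F_p$ is the fiber over $p\in\PP^1$, then
$$
 \Sigma=\sum_dq^d\,\chi\Big(F_p,\ \lambda(\Omega_{\mathrm{rel}})\cdot\OO(-E)\cdot\prod_{i=1}^4\ev_i^*a_i\Big)
$$
is independent of $p$. So is the series $\Sigma'$ defined with $E+E_4$ in place of $E$.

Take $p=12|34$. By stability, the degree on the side of $\{1,2\}$ strictly increases along the chain of separating nodes. Hence $F_p$ is the reduced union of the smooth divisors $F_{d',d''}=\ol M_{d'}\times_X\ol M_{d''}$ with $d'+d''=d$, where the third point of the first curve is glued to the first point of the second. The components with larger $d'$ meet $F_{d',d''}$ along the divisor $D_1''$ pulled back from $D_1\subseteq\ol M_{d''}$, and components with incomparable $d'$ are disjoint. Thus
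$$
 [\OO_{F_p}]=\sum[\OO_{F_{d',d''}}(-D_1'')].
$$
With similar notation, $E$ restricts to $D_0'+D_1'+D_2'+D_0''+D_2''$, and $E_4$ to $D_3''$. Evaluation maps are smooth on every boundary stratum, by homogeneity. The residue sequence then shows that $\Omega_{\mathrm{rel}}$ restricts to the class $\Omega(\log D')+\Omega(\log D'')-\Omega_X$. Flat base change gives
$$
 \Sigma=\chi\big(X,\lambda_X\cdot((a_1\star a_2)\star a_3)\cdot a_4\big),
 \qquad
 \Sigma'=\langle a_1\star a_2,a_3,a_4\rangle.
$$
Since $\Sigma$ is symmetric in $a_1,a_2,a_3$, the product is associative.

Next take $p$ general and $a_4=1$. Forgetting the fourth point gives a proper representable morphism $g\colon F_p\to\ol M_d$. It is an isomorphism over $M_d$, and $g^{-1}(D)$ is the boundary $\del$ of $F_p$. For such a morphism, $Rg_*(\Omega^k(\log\del)(-\del))=\Omega^k(\log D)(-D)$; this is the dual of \cite[Theorem~31.1]{MP}, applied \'etale locally. Hence $\Sigma'=\langle a_1,a_2,a_3\rangle$, which is the stated characterization. Taking $a_2=1$ in it gives $a_1\star1=a_1$.
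\end{proof}

Define $N_{uv}^{w,d}$ by $S^u\star S^v=\sum N_{uv}^{w,d}q^dS^w$. Let $K_{uv}^{w,d}\in R(T)$ be the structure constants of equivariant quantum $K$-theory in the basis $\OO^w=[\OO_{X^w}]$. Throughout the paper,
$$
 r=c(d)+\ell(w)-\ell(u)-\ell(v).
$$
Write $\vee$ for duality in $K$-theory, so $(e^\gamma)^\vee=e^{-\gamma}$.

\begin{lemma}\label{l:limit}
We have $\lim_{t\to\infty}t^{-r}N_{uv}^{w,d}=(K_{uv}^{w,d})^\vee$.
\end{lemma}
\begin{proof}
The leading term of $\lambda(E)$ is $(-t)^{\operatorname{rk}E}\det E$. Schubert varieties have rational singularities, so
$$
 t^{\ell(w)}S^w\longrightarrow(-1)^{\ell(w)}[\omega_{X^w}]\,[\omega_X]^{-1}=(\OO^w)^\vee.
$$
Likewise, by Grothendieck duality, $t^{-c(d)}$ times the coefficient of $q^d$ in $a_1^\vee\star a_2^\vee$ tends to
$$
 (-1)^{c(d)}\ev_{3*}\big(\omega_{\ol M_d/X}(D_3)\,\ev_1^*a_1^\vee\,\ev_2^*a_2^\vee\big)
 =\big(\ev_{3*}(\OO(-D_3)\,\ev_1^*a_1\,\ev_2^*a_2)\big)^\vee.
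$$
The class being dualized on the right is the coefficient of $q^d$ in the quantum $K$-theory product \cite[Remark~5.3]{BM}, \cite[Proposition~2.2]{BCMP}.
\end{proof}

\section{Main theorems}\label{s:main}

With $n(\delta,k)$ as in Section~\ref{sub:lie}, set
\begin{equation}\label{eq:h}
 h=\prod_{\delta\ne0}\ \prod_{0\le j<(c(\delta)-1)/2}\big(1-t^jq^\delta\big)^{n(\delta,j+1)-n(\delta,j)}.
\end{equation}
The exponents are nonnegative, since $n(\delta,k)$ is the multiplicity of the weight $2k-c(\delta)$ in a representation of the principal $\mathfrak{sl}_2$ of the dual Levi subalgebra. So $h$ is a polynomial. For projective space $h=1-q$, and for $G/B$ it is $\prod_{\beta\in R^+}(1-t^{\operatorname{ht}\beta^\vee-1}q^{\beta^\vee})$. For $\beta\in R^+$, write
$$
 \eta_\beta=\frac{e^{-\beta}-1}{1-te^{-\beta}}
 \qquad\text{and}\qquad
 \kappa_\beta=\frac{1-t}{1-te^{-\beta}}=1+t\eta_\beta.
$$

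\begin{thm}\label{t:main}
Let $X=G/P$, and define $C_{uv}^{w,d}$ by
$$
 h\cdot S^u\star S^v=\sum_{w,d}C_{uv}^{w,d}\,q^d\,S^w.
$$
Then $(-1)^rC_{uv}^{w,d}$ is a nonnegative integer combination of terms
\begin{equation}\label{eq:term}
 t^p\,e^{-\gamma}\prod_{\beta\in I}\eta_\beta\prod_{\beta\in J}\kappa_\beta,
\end{equation}
where $I,J\subseteq R^+$ are disjoint, $0\le p\le r+|I|$, and $\gamma\in\Lambda\cap\sum_{\beta\in J}[0,1]\beta$.
\end{thm}

No cancellation is possible among the terms \eqref{eq:term}, since all are positive when each $e^{-\alpha_i}>1$ and $t>0$ is small.

The multiplicities in Theorem~\ref{t:main} are Hodge numbers. Section~\ref{s:characters} attaches to each Hodge summand $\cN$ on $U$ a finite sum $\spec(\cN)$. By definition, it is a nonnegative integer combination of terms \eqref{eq:term} with $I\cap J=\varnothing$, $p\in\ZZ$, and $\gamma$ a rational point of $\sum_{\beta\in J}[0,1]\beta$.

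\begin{thm}[Structure constants as Hodge numbers]\label{t:strong}
Fix $u,v,w,d$. There are an affine $T$-variety $Z^Q$ over $U$ and a unit $\Phi$ on $Z^Q$, of some weight $\mu\in\Lambda$, with the following property for $\eps=1/m$ and all large $m$. The direct image to $U$ with proper supports of the intersection complex of $Z^Q$, twisted by $\Phi^{-\eps}$, is a single Hodge summand $\cN$, and
$$
 (-1)^rC_{uv}^{w,d}=e^{\eps\mu}\spec(\cN).
$$
\end{thm}
\begin{proof}
The pair $(Z^Q,\Phi)$ is constructed in Section~\ref{s:incidence}. Corollary~\ref{c:IC} expresses $C_{uv}^{w,d}$ as an alternating sum over the cohomology modules of the direct image. By Theorem~\ref{t:vanishing}, only the one in degree $r$ can be nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The polytopes $\sum_{\beta\in J}[0,1]\beta$ are compact. So for large $m$, any $\gamma\in\Lambda$ with $\gamma+\eps\mu$ in one of them lies in it as well. Theorem~\ref{t:strong} writes $(-1)^rC_{uv}^{w,d}$ as a sum of terms \eqref{eq:term} with $\gamma+\eps\mu\in\sum_{\beta\in J}[0,1]\beta$. Grading by $(\Lambda\otimes\QQ)/\Lambda$, we may keep only the terms with $\gamma\in\Lambda$.

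It remains to bound $p$. As $t\to0$, the leading part of \eqref{eq:term} is $t^pe^{-\gamma}\prod_I(e^{-\beta}-1)$. Such expressions cannot cancel, and $C_{uv}^{w,d}$ is regular at $t=0$, so $p\ge0$. As $t\to\infty$, the leading part is
\begin{equation}\label{eq:infty}
 t^{p-|I|}\,e^{-\gamma+\sum_J\beta}\prod_{\beta\in I}(e^\beta-1).
\end{equation}
These cannot cancel either. Since $j<c(\delta)$ in \eqref{eq:h}, Lemma~\ref{l:limit} gives
\begin{equation}\label{eq:Climit}
 \lim_{t\to\infty}t^{-r}C_{uv}^{w,d}=(K_{uv}^{w,d})^\vee.
\end{equation}
Hence $p-|I|\le r$.
\end{proof}

\section{Applications to Schubert calculus}\label{s:applications}

\begin{cor}\label{c:GB}
If $X=G/B$, or more generally if $c(d)$ is even for all $d$, then Theorem~\ref{t:main} also holds with $N_{uv}^{w,d}$ in place of $C_{uv}^{w,d}$.
\end{cor}
\begin{proof}
The coefficient of $q^\delta$ in $1/h$ lies in $\NN[t]$ and has degree at most $c(\delta)$. The parity of $r$ does not depend on $d$.
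\end{proof}

\begin{cor}\label{c:QK}
For every $G/P$, the signed quantum $K$-theory constant $(-1)^rK_{uv}^{w,d}$ is a nonnegative integer combination of terms $e^{-\gamma}\prod_{\beta\in I}(e^{-\beta}-1)$, where $I\subseteq R^+$ and $\gamma\in\Lambda\cap\sum_{\beta\in R^+\smallsetminus I}[0,1]\beta$. In particular, it lies in $\NN[e^{-\alpha_i}-1]$.
\end{cor}
\begin{proof}
Combine \eqref{eq:infty} with \eqref{eq:Climit} and dualize. If $\gamma$ is a sum of simple roots, then $e^{-\gamma}-1\in\NN[e^{-\alpha_i}-1]$.
\end{proof}

The last assertion of the corollary is the theorem of \cite{BCMP,Yan}. Its case $d=0$ is the Griffeth--Ram conjecture, proved in \cite{AGM}.

\begin{cor}\label{c:segre}
For every $G/P$, the coefficient of $S^w$ in the ordinary product $S^u\cdot S^v$ is $(-1)^{\ell(w)-\ell(u)-\ell(v)}$ times a sum of terms \eqref{eq:term}.
\end{cor}
\begin{proof}
Set $q=0$ in Theorem~\ref{t:main}.
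\end{proof}

At $t=0$ the class $S^w$ is that of the ideal sheaf of the boundary of $X^w$, and Corollary~\ref{c:segre} gives the Graham--Kumar conjecture for that basis, also proved in \cite{AGM}.

\begin{cor}\label{c:noneq}
Nonequivariantly, $(-1)^rC_{uv}^{w,d}$ is a polynomial in $t$ of degree at most $r$ with nonnegative integer coefficients.
\end{cor}
\begin{proof}
When all characters are set equal to $1$, we have $\eta_\beta=0$ and $\kappa_\beta=1$.
\end{proof}

The case $d=0$, $t=1$ is the sign alternation of \cite{SSW}.

\section{Transversality and a unit on the incidence variety}\label{s:incidence}

Fix $u,v,w$ for the rest of the paper. Let $Y=U\times\wt X^u\times\wt X^v\times\wt X_w$, where $T$ acts on $U$ by conjugation, and map it to $X^3$ by
$$
 (g,y_1,y_2,y_3)\longmapsto\big(\phi(y_1),\,g\phi(y_2),\,\phi(y_3)\big).
$$
Its boundary is $\del^u+\del^v+\del_w$, with complement $Y^\circ$. Define
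$$
 \ol Z=\ol M_d\times_{X^3}Y,\qquad Z=M_d\times_{X^3}Y^\circ,\qquad Z^Q=Q_d\times_{X^3}Y^\circ.
$$
We write $f$ for the projection of any of these to $U$, and $\iota$ for the projection $Z^Q\to Q_d$. Divisors on $\ol M_d$ and $Y$ keep their names when pulled back to $\ol Z$. Set
$$
 E=D_0+D_1+D_2+\del^u+\del^v\qquad\text{and}\qquad\Delta=E+D_3+\del_w.
$$

\begin{lemma}\label{l:transverse}
The stack $\ol Z$ is empty or smooth of pure dimension $\dim U+r$, and $\Delta$ is a normal crossings divisor with complement $Z$. The complex $\iota^*\IC_d[\dim U+r]$ is the perverse intersection complex of $Z^Q$.
\end{lemma}
\begin{proof}
Let $Y'$ be $Y$ or an intersection of components of its boundary. We claim that the action map $G\times Y'\to X^3$ is smooth. At a point of $1\times Y'$, the image of its differential contains the tangent vectors coming from the diagonal $\mathfrak g\subseteq\mathfrak g^3$ and from
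$$
 \mathfrak b^-\oplus(\mathfrak u+\operatorname{Ad}_g\mathfrak b^-)\oplus\mathfrak b=\mathfrak b^-\oplus\mathfrak g\oplus\mathfrak b.
$$
These span $\mathfrak g^3$, and the claim follows by equivariance.

By base change, $G\times(M\times_{X^3}Y')\to M$ is smooth for every $G$-equivariant $M\to X^3$. Taking for $M$ the strata of $\ol M_d$ proves the first statement. Taking $M=Q_d$ proves the second, since intersection complexes are preserved by smooth pullback.
\end{proof}

\begin{lemma}\label{l:class}
In $K_T(U)$ we have $f_*\big(\lambda(\Omega_{\ol Z}(\log\Delta))\cdot\OO(-E)\big)=N_{uv}^{w,d}\cdot\lambda(\Omega_U)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:transverse}, $\ol Z$ is the transverse fiber product of $U\times\ol M_d$ and $Y$ over $U\times X^3$, and
$$
 [\Omega_{\ol Z}(\log\Delta)]=[\Omega_U]+[\Omega_{\ol M_d}(\log D)]+[\Omega_{Y/U}(\log)]-[\Omega_{X^3}].
$$
Push the class $\lambda(\Omega_{Y/U}(\log))\,\OO(-\del^u-\del^v)/\lambda(\Omega_{X^3})$ forward from $Y$ to $U\times X^3$. Over $1\in U$ the result is $S^u\boxtimes S^v\boxtimes S_w$. By homotopy invariance, it is the pullback of this class from $X^3$. Base change now identifies the left side of the lemma with
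$$
 \lambda(\Omega_U)\cdot\chi\big(\ol M_d,\ \lambda(\Omega(\log D))\,\OO(-D_0-D_1-D_2)\,\ev_1^*S^u\,\ev_2^*S^v\,\ev_3^*S_w\big).
$$
The Euler characteristic equals $N_{uv}^{w,d}$ by \eqref{eq:dual}.
\end{proof}

Let $V=\bigotimes V_i$ have highest weight $\varpi$, and let $p_w$ be the coordinate on $V$ dual to a vector of weight $w\varpi$. On both $X^w$ and $X_w$, it vanishes exactly off the open cell. A quasimap gives a $V$-valued polynomial $\psi=\bigotimes\psi_i$, up to scalar. Define
$$
 \Phi=\frac{p_u(\psi(0))\cdot p_v(g^{-1}\psi(1))}{p_w(\psi(\infty))^2}.
$$
This is a unit on $Z^Q$. Its weight $\mu=2w\varpi-u\varpi-v\varpi$ is independent of $d$.

\begin{lemma}\label{l:unit}
The variety $Z^Q$ is affine. On $\ol Z$, the divisor of zeros of $\Phi$ has support $D_1+D_2+\del^u+\del^v$, and the divisor of poles has support $D_3+\del_w$.
\end{lemma}
\begin{proof}
Consider the closed subset of $U\times\ol Q_d$ where $\psi(0)$, $g^{-1}\psi(1)$ and $\psi(\infty)$ lie in the affine cones over $X^u$, $X^v$ and $X_w$. The three factors in $\Phi$ are sections of an ample line bundle on it, and $Z^Q$ is the locus where their product is nonzero. Thus $Z^Q$ is affine.

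On $\ol Z$, the section $p_u(\psi(0))$ vanishes precisely when $0$ is a base point or the first marked point leaves the open cell of $X^u$. This is the locus $D_1+\del^u$. The other two factors are treated in the same way. The three loci have no common component, by Lemma~\ref{l:transverse}.
\end{proof}

\section{Characters of Hodge modules}\label{s:characters}

Characters of Hodge filtrations are related to motivic Chern classes in \cite{DM}, and the compatibility of those classes with nearby cycles is due to Sch\"urmann \cite{Sch}. We need a formula that also keeps track of the torus weights.

Identify $U$ with an affine space with coordinates $x_\beta$ of weight $-\beta$, for $\beta\in R^+$, and fix an order on $R^+$. Let $\cN$ be a Hodge summand on $U$. For $s=(s_\beta)\in[0,1]^{R^+}$, apply the functors $\gr^V_{-s_\beta}$ along $x_\beta=0$ in turn. The result is a finite-dimensional filtered vector space $\cN_s$, which is zero for all but finitely many $s$. Define
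$$
 \spec(\cN)=\sum_{s,k}\dim\gr^F_k\cN_s\cdot t^{-k}\prod_{\beta\in R^+}g_\beta(s_\beta),
 \qquad
 g_\beta(a)=\begin{cases}
 \eta_\beta&\text{if }a=0,\\
 t^{-1}e^{-a\beta}\kappa_\beta&\text{if }0<a<1,\\
 t^{-1}&\text{if }a=1.
 \end{cases}
$$
No torus action on $\cN$ is used in this definition. By exactness of nearby and vanishing cycles and strictness of morphisms, $\spec$ is additive on exact sequences of mixed Hodge modules. The same holds on isotypic parts for the action of a finite group.

Suppose now that $T$ acts algebraically on $\cN$, compatibly with $F$ and with its action on $\cD_U$. Each $F_k\cN$ is a finitely generated $\CC[U]$-module, so it has finite-dimensional weight spaces, and we may form the series
$$
 H(\cN)=\sum_kt^{-k}\ch\gr^F_k\cN.
$$
For example, $H(\omega_U)=\prod_\beta te^{-\beta}/(1-e^{-\beta})$. Here rational functions are expanded in powers of $t^{-1}$ and $e^{-\beta}$. For $\xi\in\mathfrak t$, let $\xi_U=-\sum\beta(\xi)x_\beta\del_{x_\beta}$ be the corresponding vector field.

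\begin{prop}\label{p:character}
Suppose there is $\nu\in\Lambda\otimes\QQ$ such that each $\xi\in\mathfrak t$ acts on $\cN$ by $n\mapsto\nu(\xi)n-n\xi_U$. Then
$$
 H(\cN)=e^\nu\spec(\cN)\,H(\omega_U).
$$
\end{prop}
\begin{proof}
Let $V$ be the filtration along the first coordinate $x_\beta$, and put $z=e^{-\beta}$. It is $T$-stable by uniqueness. On each weight space of $F_k\cN$ it is exhaustive, and it is separated because $F_kV_{-1-j}\cN\subseteq(F_k\cN)x_\beta^j$ by \eqref{eq:V}. Hence $H(\cN)=\sum_{a\in\QQ}H(\gr_a^V\cN)$.

By \eqref{eq:V}, passing from $\gr^V_a$ to $\gr^V_{a-1}$ multiplies $H$ by $z$ when $a<0$. Passing to $\gr^V_{a+1}$ multiplies it by $(tz)^{-1}$ when $a>-1$. Summing the geometric series gives
$$
 H(\cN)=\sum_{0\le a\le1}H(\gr^V_{-a}\cN)\,\sigma(a),
 \qquad
 \sigma(a)=\begin{cases}
 \frac{tz}{tz-1}&\text{if }a=0,\\[2pt]
 \frac1{1-z}+\frac1{tz-1}&\text{if }0<a<1,\\[2pt]
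 \frac1{1-z}&\text{if }a=1.
 \end{cases}
$$
In all three cases, $z^a\sigma(a)=g_\beta(a)\cdot tz/(1-z)$. Repeating this for the other coordinates, we obtain
$$
 H(\cN)=H(\omega_U)\sum_sH(\cN_s)\prod_\beta e^{s_\beta\beta}g_\beta(s_\beta).
$$
The commuting operators $x_\beta\del_{x_\beta}$ act on $\cN_s$, each with the single eigenvalue $-s_\beta$. By hypothesis, the only weight of $T$ on $\cN_s$ is therefore $\nu-\sum s_\beta\beta$. The formula follows.
\end{proof}

\section{Structure constants from direct images}\label{s:coefficients}

We work with finitely many degrees at a time, namely those bounded by a fixed one. Choose an integer $m$ that exceeds $2|d|$ and the orders of all zeros and poles of $\Phi$ on $\ol Z$, for each of these degrees $d$. Put $\eps=1/m$.

Let $\LL$ be the direct image of $\QQ$ from the cyclic cover $y^m=\Phi$ of $Z^Q$. The group $\mu_m$ acts on it. A superscript $\eps$ will denote the isotypic part for the character that picks out the connection $\OO\cdot\Phi^{-\eps}$; call the corresponding local system $L$. For a complex $\cK$ of mixed Hodge modules on $Q_d$, define
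$$
 \cN^i(\cK)=\big(\cH^{i+\dim U}f_!(\iota^*\cK\otimes\LL)\big)^\eps,
 \qquad
 \Theta(\cK)=e^{\eps\mu}\sum_i(-1)^i\spec\cN^i(\cK).
$$
Since $\spec$ is additive, $\Theta(\cK)$ depends only on the class of $\cK$ in the Grothendieck group.

\begin{prop}\label{p:coefficient}
If $j\colon M_d\to Q_d$ is the inclusion, then $\Theta(j_!\QQ)=N_{uv}^{w,d}$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:unit}, the connection $\mathrm d-\eps\,\mathrm d\Phi/\Phi$ on $\cL=\OO_{\ol Z}(-E)$ has residue $1$ along $D_0$ and residues in $(0,1)$ along the rest of $\Delta$. Theorem~\ref{t:saito} therefore applies: $\cN^i=\cN^i(j_!\QQ)$ is $R^{i+\dim U}f_*\cC$.

The torus acts on the filtered complex $\cC$, because $\mathrm d\Phi/\Phi$ is invariant. By Cartan's formula, contraction with the logarithmic vector field defined by $\xi\in\mathfrak t$ is a homotopy between the action of $\xi$ and the map $n\mapsto\eps\mu(\xi)n-n\xi_U$. Proposition~\ref{p:character} thus gives
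$$
 \sum_i(-1)^iH(\cN^i)=\Theta(j_!\QQ)\,H(\omega_U).
$$
By strictness, the left side can be computed from the sheaves
$$
 \gr_k^F\cC^p=\Omega^p_{\ol Z}(\log\Delta)(-E)\otimes\operatorname{Sym}^{k+p}\mathfrak u.
$$
It equals
$$
 (-1)^{\dim U}\,\chi\big(\ol Z,\lambda(\Omega(\log\Delta))\,\OO(-E)\big)\prod_{\beta\in R^+}\frac1{1-t^{-1}e^\beta}.
$$
By Lemma~\ref{l:class}, this is
$$
 N_{uv}^{w,d}\prod_{\beta\in R^+}\frac{-(1-te^{-\beta})}{(1-e^{-\beta})(1-t^{-1}e^\beta)}=N_{uv}^{w,d}\,H(\omega_U).\qedhere
$$
\end{proof}

\section{Intersection cohomology of quasimap spaces}\label{s:quasimaps}

The stalks of $\IC_d$ were determined by Braverman, Finkelberg, Gaitsgory and Mirkovi\'c \cite{BFGM}. We need a version of their result for Hodge modules, but only in the Grothendieck group, where it follows from a self-duality argument in the manner of \cite{KL}.

Let $C=\PP^1\smallsetminus\{0,1,\infty\}$ and $C^\delta=\prod_i\operatorname{Sym}^{\delta_i}C$. Write $K_0$ for the Grothendieck group of mixed Hodge modules, and set
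$$
 \mathbf R=\prod_\delta K_0(C^\delta)\qquad\text{and}\qquad\mathbf K=\prod_dK_0(Q_d).
$$
Addition of divisors and addition of base points are finite morphisms. Pushing external products forward along them makes $\mathbf R$ a commutative ring and $\mathbf K$ an $\mathbf R$-module. Let $\mathbf j$, $\mathbf{ic}$ and $\mathbf m$ be the elements of $\mathbf K$ with components $[j_!\QQ]$, $[\IC_d]$ and $[\pi_*\QQ|_{Q_d}]$. For $\delta\neq0$ and $j\in\ZZ$, embed $\operatorname{Sym}^nC$ in $C^{n\delta}$ by multiplying divisors by $\delta$, and set
$$
 \zeta_{\delta,j}=\sum_{n\ge0}\big[\QQ_{\operatorname{Sym}^nC}(-nj)\big]\in\mathbf R^\times.
$$

Let $F_\delta$ be a fiber of $\ol M_{0,1}(X,\delta)\to X$. It is a smooth proper stack, and its $T$-fixed components are finite quotients of products of spaces $\ol M_{0,n}$. Its cohomology is therefore of Hodge type $(p,p)$. Write $P(F_\delta)\in\NN[t]$ for its Poincar\'e polynomial, with $t$ in degree two. Define integers $b(\delta,j)$ by
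$$
 1+\sum_{\delta\ne0}P(F_\delta)\,q^\delta=\prod_{\delta,j}(1-t^jq^\delta)^{-b(\delta,j)}.
$$

\begin{lemma}\label{l:tails}
We have $\mathbf m=\big(\prod_{\delta,j}\zeta_{\delta,j}^{\,b(\delta,j)}\big)\,\mathbf j$.
\end{lemma}
\begin{proof}
Let $A=\bigoplus A_\delta$, where $A_0=\QQ$ and each $A_\delta$ is a finite sum of Tate structures. Stratify $C^\delta$ by the multiplicities of a divisor $\sum\delta_kx_k$. Each stratum carries a variation of Hodge structure with fiber $\bigotimes_kA_{\delta_k}$, whose monodromy permutes the factors. Let $\cE(A)\in\mathbf R$ be the sum of their extensions by zero. Splitting a divisor in two amounts to splitting each $\delta_k$, so $\cE(A\otimes A')=\cE(A)\cE(A')$. If $A$ has Poincar\'e series $(1-t^jq^\delta)^{-1}$, then $\cE(A)=\zeta_{\delta,j}$. Taking $A_\delta=H^*(F_\delta)$, and moving factors with negative exponent to the other side, we get $\cE(A)=\prod\zeta_{\delta,j}^{\,b(\delta,j)}$.

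Now stratify $Q_d$ by the multiplicities of the base divisor. Over the quasimap with base divisor $\sum\delta_kx_k$ and underlying map $\varphi$, the fiber of $\pi$ is the product of the fibers of $\ol M_{0,1}(X,\delta_k)\to X$ over the points $\varphi(x_k)$. This description holds in families once the $x_k$ are ordered. The direct images of $\QQ$ under $\ol M_{0,1}(X,\delta)\to X$ are constant, since the map is $G$-equivariant and $X$ is simply connected, and they lie in even degrees. Hence $\mathbf m$ and $\cE(A)\,\mathbf j$ agree on every stratum.
\end{proof}

\begin{lemma}\label{l:exponents}
We have $b(\delta,j)-b(\delta,c(\delta)-1-j)=n(\delta,j+1)-n(\delta,j)$.
\end{lemma}
\begin{proof}
Extend $P$ to the Hodge--Deligne polynomial. The generating function of the varieties $M_d$ is an Eisenstein series (compare \cite{Man}), with value
\begin{equation}\label{eq:GK}
 \sum_dP(M_d)\,q^d=P(X)\prod_{\delta,k}\Big(\frac{1-t^kq^\delta}{1-t^{k+1}q^\delta}\Big)^{n(\delta,k)}.
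\end{equation}
We recall why. Work over a field with $t$ elements, and let $U_P^-$ be the unipotent radical of the parabolic opposite to $P$. Maps sending $\infty$ to the base point of $X$ are rational maps to $U_P^-$ with value $1$ at $\infty$. These correspond bijectively to their collections of polar parts in $U_P^-(\OO_x)\backslash U_P^-(K_x)$, for closed points $x\in\mathbb A^1$, and the degree is a sum of local contributions. By the Gindikin--Karpelevich formula \cite{Lan,Har}, the local generating function at a rational point is
$$
 \prod_{\delta,k}\Big(\frac{1-t^{k-1}q^\delta}{1-t^kq^\delta}\Big)^{n(\delta,k)},
$$
and at a general $x$ one raises $t$ and $q$ to the power $\deg x$. The product over $\mathbb A^1$ gives \eqref{eq:GK} for numbers of points. Katz's theorem \cite[Appendix]{HR} converts this to Hodge--Deligne polynomials.

The graph space $\Gamma_d=\ol M_{0,0}(X\times\PP^1,(d,1))$ maps to $\ol Q_d$, and the proof of Lemma~\ref{l:tails} applies to it with $\PP^1$ in place of $C$. Since $\operatorname{Sym}^n\PP^1=\PP^n$, we obtain
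$$
 \sum_dP(\Gamma_d)\,q^d=P(X)\prod_{\delta,k}(1-t^kq^\delta)^{-x(\delta,k)},
$$
where
$$
 x(\delta,k)=n(\delta,k-1)-n(\delta,k)+b(\delta,k)+b(\delta,k-1).
$$
The stack $\Gamma_d$ is smooth and proper of dimension $\dim X+c(d)$. Poincar\'e duality for $\Gamma_d$ and $X$ therefore gives $x(\delta,k)=x(\delta,c(\delta)-k)$. Write $a_j$ for the left side of the lemma. Using \eqref{eq:sym}, this symmetry becomes
$$
 a_k+a_{k-1}=n(\delta,k+1)-n(\delta,k-1).
$$
The only solution with finite support is $a_k=n(\delta,k+1)-n(\delta,k)$.
\end{proof}

\begin{prop}\label{p:IC}
We have $\mathbf{ic}=\mathbf a\,\mathbf j$, where
$$
 \mathbf a=\prod_{\delta\ne0}\ \prod_{0\le j<(c(\delta)-1)/2}\zeta_{\delta,j}^{\,n(\delta,j+1)-n(\delta,j)}.
$$
\end{prop}
\begin{proof}
Each $K_0$ has a basis of simple Hodge modules, and these are pure. Define the \emph{excess} of a simple module to be its weight minus $\dim Q_d$ on $Q_d$, and its weight minus $c(\delta)$ on $C^\delta$. External products and finite direct images preserve purity, so excess is additive under multiplication. Let bar denote Verdier duality followed by the Tate twist $(-\dim Q_d)$ or $(-c(\delta))$, respectively. It respects multiplication and negates excess.

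The element $\mathbf{ic}$ is bar-invariant of excess zero. The element $\mathbf m$ is bar-invariant, because $\pi$ is proper and the coarse space of $\ol M_d$ is a rational homology manifold. The $n$th term of $\zeta_{\delta,j}$ has excess $n(2j+1-c(\delta))$, and bar sends $\zeta_{\delta,j}$ to $\zeta_{\delta,c(\delta)-1-j}$. Lemmas~\ref{l:tails} and~\ref{l:exponents} thus give $\mathbf m=\mathbf p\,\mathbf a\,\mathbf j$ for a bar-invariant unit $\mathbf p\in\mathbf R$. Hence $\mathbf a\,\mathbf j$ is bar-invariant.

All terms of $\mathbf a-1$ have negative excess. So do all terms of $\mathbf j-\mathbf{ic}$. Indeed, with $N=\dim Q_d$, the module $\cH^ij_!\QQ[N]$ vanishes for $i>0$ and has weights at most $N+i$. The weight $N$ part of $\cH^0$ is a semisimple quotient, so it has no summand supported off $M_d$, and it equals $\IC_d[N]$.

It follows that $\mathbf a\,\mathbf j-\mathbf{ic}$ is bar-invariant and involves only negative excess. It is therefore zero.
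\end{proof}

\begin{cor}\label{c:IC}
We have $\Theta(\IC_d)=C_{uv}^{w,d}$.
\end{cor}
\begin{proof}
For $\mathbf k=(\cK_d)\in\mathbf K$, put $\Theta(\mathbf k)=\sum\Theta(\cK_d)q^d$, truncated to our range of degrees. By Propositions~\ref{p:coefficient} and~\ref{p:IC}, it suffices to show that
\begin{equation}\label{eq:zeta}
 \Theta(\zeta_{\delta,j}\,\mathbf k)=(1-t^jq^\delta)\,\Theta(\mathbf k).
\end{equation}
Adding a base point $\delta x$ with $x\in C$ multiplies $\psi(z)$ by $(z-x)^{|\delta|}$. This preserves the evaluation map to $X^3$ and multiplies $\Phi$ by $(x(x-1))^{|\delta|}$. Let $L_\delta$ be the local system on $C$ defined by $(x(x-1))^{-\eps|\delta|}$. By the K\"unneth formula, multiplying by the $n$th term of $\zeta_{\delta,j}$ tensors the graded module $\cN^\bullet$ with the graded symmetric power $\operatorname{Sym}^nH^*_c(C,L_\delta)$, and twists it by $(-nj)$.

The extension of $L_\delta$ with residues in $(0,1]$ is $\OO_{\PP^1}(-[0]-[1])$. Its logarithmic de Rham complex has terms $\OO(-2)$ and $\OO(-1)$. Thus $H_c^*(C,L_\delta)$ is one-dimensional, in degree $1$ and in $\gr^F_0$. Its graded symmetric powers vanish for $n\ge2$. The twist $(-j)$ multiplies $\spec$ by $t^j$, so the term $n=1$ contributes $-t^jq^\delta$. This proves \eqref{eq:zeta}.
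\end{proof}

\begin{example}\label{ex:P}
For $X=\PP^n$ the variety $Q_d$ is smooth, so $\IC_d=\QQ$. If $d\ge2$, the values $\psi(0),\psi(1),\psi(\infty)$ are independent. Then $Z^Q\cong U\times(\CC^*)^2\times\mathbb A^k$ for some $k$, and $\Phi$ is the product of the two torus coordinates. The twisted cohomology vanishes, so $C_{uv}^{w,d}=0$. Since $h=1-q$, the constant $N_{uv}^{w,d}$ is the same for all $d\ge1$.

Take $n=2$, with $X^u=X^v$ a point and $X_w$ a line. For $d=1$ we have $r=0$. By Corollary~\ref{c:noneq} and \eqref{eq:Climit}, the nonequivariant value of $N_{uv}^{w,1}=C_{uv}^{w,1}$ is the Gromov--Witten invariant $1$. Hence $N_{uv}^{w,2}=1$ nonequivariantly, although $r=3$ for $d=2$. The factor $h$ cannot be dropped from Theorem~\ref{t:main}.
\end{example}

\section{A vanishing theorem for quasimaps}\label{s:vanishing}

\begin{thm}\label{t:vanishing}
We have $\cN^i(\IC_d)=0$ for all $i\ne r$.
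\end{thm}
\begin{proof}
This is a statement about the underlying constructible complexes. By Lemma~\ref{l:transverse}, the complex $\cK=\iota^*\IC_d\otimes L[\dim U+r]$ is perverse on $Z^Q$. We must show that $Rf_!\cK$ is perverse.

Let $Z'=\pi^{-1}(Q_d)\times_{X^3}Y^\circ$. It comes with a proper map $\pi'\colon Z'\to Z^Q$ and an open embedding $k\colon Z'\to\ol Z$, whose complement is $\Delta-D_0$. By Lemma~\ref{l:unit} and the choice of $m$, the local system $L'=\pi'^*L$ has nontrivial monodromy around every branch of this normal crossings divisor. A nontrivial rank one local system on a punctured polydisk has no cohomology, so $k_!L'=Rk_*L'$. Since $\ol Z$ is proper over $U$, the natural transformation $Rf_!\to Rf_*$ is an isomorphism on the complex
$$
 R\pi'_*L'=\iota^*R\pi_*\CC\otimes L.
$$
The coarse space of $\pi^{-1}(Q_d)$ is a rational homology manifold, proper and birational over $Q_d$. By the decomposition theorem \cite{BBD}, $\IC_d$ is a direct summand of $R\pi_*\QQ|_{Q_d}$. Hence $Rf_!\cK\to Rf_*\cK$ is an isomorphism too.

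Finally, $Z^Q$ is affine by Lemma~\ref{l:unit}. Artin's vanishing theorem \cite[4.1]{BBD} places $Rf_*\cK$ in perverse degrees $\le0$ and $Rf_!\cK$ in perverse degrees $\ge0$. Being isomorphic, both are perverse.
\end{proof}

This completes the proofs of Theorems~\ref{t:strong} and~\ref{t:main}.

\end{document}
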